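\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}

\begin{document}

\title{Hyperbolic components of McMullen maps with arbitrary exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every hyperbolic component of the family $z^n+\lambda z^{-m}$ is bounded by a Jordan curve, for all $n\ge2$ and $m\ge1$. This was known for $n=m\ge3$. In the same range, the escape components have pairwise disjoint closures, the bounded ones are quasidisks, and cusps are dense on the boundary of the unbounded one. Outside the unbounded component, the immediate basin of infinity is always a Jordan domain.
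\end{abstract}

\subjclass[2020]{Primary 37F46; Secondary 37F10, 37F15}
\keywords{McMullen map, hyperbolic component, Jordan curve, cut ray}
\maketitle

\section{Introduction}

Fix integers $n\ge2$ and $m\ge1$. The \emph{McMullen maps} \cite{Mc} are
$$f_\lambda(z)=z^n+\lambda z^{-m},\qquad \lambda\in\C^*.$$
The point $\infty$ is a superattracting fixed point; let $B(f_\lambda)$ be its immediate basin. The \emph{free} critical points are the roots of $z^{n+m}=m\lambda/n$, and their orbits agree up to rotation. The map is hyperbolic when these orbits tend to $\infty$ or to another attracting cycle. Hyperbolic components of the first kind are called \emph{escape domains}. Exactly one of them is unbounded. It is denoted by $\HH_0$ and consists of the maps whose Julia set is a Cantor set. The others are the Sierpi\'nski holes and, when $1/n+1/m<1$, the McMullen domain, which is a punctured neighborhood of $0$; see \cite{DLU,S1}. We add $0$ to the McMullen domain, and we take boundaries of parameter sets in $\C$.

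Most of what is known about these boundaries assumes $n=m\ge3$. In that case, Devaney \cite{D1} proved that the McMullen domain is a Jordan domain. Qiu, Wang and Yin \cite{QWY} proved that $B(f_\lambda)$ is a Jordan domain for $\lambda\notin\HH_0$. Qiu, Roesch, Wang and Yin \cite{QRWY} then answered a question of Devaney by showing that all hyperbolic components are bounded by Jordan curves. Later, Qiu, Roesch and Y.~Wang \cite{QRW} showed that the escape domains have disjoint closures, and that the bounded ones are bounded by quasicircles of dimension strictly between $1$ and $2$.

For other exponents, the interiors of the escape domains were studied by Roesch \cite{R} and Steinmetz \cite{S1,S2}. The puzzle of \cite{QWY} is not available there. For $n=m=2$, Gao, Yang and Zeng \cite{GYZ} record as open whether $B(f_\lambda)$ is a Jordan domain, and prove it for postcritically finite maps.

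Our main result removes every restriction on the exponents.

\begin{thm}\label{main}
For all $n\ge2$ and $m\ge1$, every hyperbolic component of the family $f_\lambda$ is bounded by a Jordan curve.
\end{thm}

This is the whole range: for $n=1$ the point $\infty$ is parabolic and no map is hyperbolic. The next three theorems also hold for all $n\ge2$ and $m\ge1$.

\begin{thm}\label{quasi}
The escape domains have pairwise disjoint closures, and each bounded escape domain is a quasidisk.
\end{thm}

\begin{thm}\label{basin}
If $\lambda\in\C^*\setminus\HH_0$, then $\partial B(f_\lambda)$ is a Jordan curve. It is a quasicircle if $\lambda\notin\overline{\HH_0}$.
\end{thm}

A parameter is a \emph{cusp} if $\partial B(f_\lambda)$ contains a parabolic cycle. Let $\nu(\theta)$ be the landing point of the parameter ray of angle $\theta\in\R/\Z$ in $\HH_0$ (Theorem \ref{param}).

\begin{thm}\label{cusp}
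A parameter $\lambda$ lies on $\partial\HH_0$ exactly when it is a cusp or the free critical points lie on $\partial B(f_\lambda)$. The parameter $\nu(\theta)$ is a cusp exactly when $\theta$ is periodic under multiplication by $n$. In particular, cusps are dense in $\partial\HH_0$.
\end{thm}

We now describe the proof and the plan of the paper. In Section \ref{escape} we divide by the rotational symmetry and parameterize $\HH_0$.

In Section \ref{cut} we construct one invariant arc from $\infty$ to $0$. It is a version of the cut rays of \cite{D2,QWY} which exists for all exponents.

In Section \ref{jordan} we prove that $\partial\HH_0$ is a Jordan curve. A single arc suffices for the puzzle, because we can determine which pieces touch each of its two sides. As in Yoccoz's theorem \cite{H}, a divergent series of moduli is then transferred to the parameter plane. We do not need the parameter pieces to be compactly nested. Instead we count the solutions of certain critical relations and apply a local length--area estimate, in the spirit of Ahlfors \cite{A}. The angle $0$ is treated by parabolic implosion, as Tan Lei \cite{T} did for the Mandelbrot set.

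Section \ref{holes} deals with the bounded escape domains, and Section \ref{other} with the remaining components. The appendix proves a combinatorial lemma.

We use the standard theory of \cite{M1} freely. We also use S\l odkowski's theorem \cite{Sl}: a holomorphic motion over a disk extends to a holomorphic motion of $\hC$ by quasiconformal maps.

\section{Escape domains and parameterizations}\label{escape}

Put $d=n+m$. The substitution $w=z^d/\lambda$ semiconjugates $f_\lambda$ to
$$F_\lambda(w)=\lambda^{n-1}g(w),\qquad g(w)=\frac{(1+w)^d}{w^m}.$$
The two families have the same hyperbolic parameters, and from now on we work with $F=F_\lambda$. We often omit $\lambda$ from the notation. Put
$$L(w)=\frac{wg'(w)}{g(w)}=\frac{nw-m}{w+1}.$$
The critical points of $F$ are $-1\mapsto0\mapsto\infty$, of local degrees $d,m,n$, and the simple critical point $c=m/n$. We write $c_j=F^j(c)$ and $v=c_1$. The \emph{postcritical set} is the closure of $\{0,\infty,c_1,c_2,\dots\}$. Let $B$ be the immediate basin of $\infty$ for $F$. Its preimage under $z\mapsto z^d/\lambda$ is $B(f_\lambda)$, so it is enough to prove Theorems \ref{basin} and \ref{cusp} for $B$.

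\begin{lem}\label{lift}
Let $\sigma$ be an arc from $v$ to $\infty$ avoiding $0$. Of the two lifts of $\sigma$ starting at $c$, one ends at $0$ and the other at $\infty$.
\end{lem}

\begin{proof}
Relative to $\{0,v,\infty\}$, the arc is isotopic to $[1,\infty]v$, whose lifts are $[0,c]$ and $[c,\infty]$.
\end{proof}

Let $\psi_\lambda(\zeta)\sim\zeta/\lambda$ be the inverse B\"ottcher coordinate, so that $F(\psi(\zeta))=\psi(\zeta^n)$. It is univalent on a maximal disk $|\zeta|>r(\lambda)\ge1$. The function $r$ is upper semicontinuous, and $\psi$ is holomorphic in $(\lambda,\zeta)$. If $r=1$, the image of $\psi$ is $B$. If $r>1$, then $\psi$ extends continuously to $|\zeta|=r$, and the image of this circle contains a critical point, which must be $c$. Together with Lemma \ref{lift}, this gives
$$\HH_0=\{\lambda:c\in B\}=\{\lambda:v\in B\}=\{\lambda:r(\lambda)>1\}.$$
For $\lambda\notin\HH_0$ we have $F^{-1}(B)=B\sqcup T$, where $T$ is a disk containing $0$.

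When we write $\psi(\zeta)$, it is understood that $|\zeta|\ge r$ and $|\zeta|>1$. The \emph{angle} of this point is $\arg\zeta/2\pi$, and the points of a given angle form a \emph{ray}. For $\lambda\in\HH_0$, Lemma \ref{lift} shows that there is a unique $\Phi(\lambda)$ with $\psi_\lambda(\Phi(\lambda))=c$.

The polar equation
$$|w|=\frac{\sin(m\vartheta/d)}{\sin(n\vartheta/d)},\qquad \vartheta=\arg w\in[-\pi,\pi],$$
defines a Jordan curve through $c$ and $-1$. It bounds a domain $Q$ which is star-shaped about $0$. By the law of sines, $d\arg(1+w)=m\arg w$ on this curve. So $g$ is real and monotone on each half of it, and $F(\partial Q)=[0,v]$.

\begin{lem}\label{slit}
If $B$ meets $\partial Q$, or if $0\ne\lambda\in\overline{\HH_0}$, then some point of $[0,v]$ has an orbit which avoids $Q$. In particular $v\notin Q$ in these cases, and $0\notin\overline{\HH_0}$.
\end{lem}

\begin{proof}
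Suppose that $B$ meets $\partial Q$, as it does for $\lambda\in\HH_0$. Take the largest $s$ such that $\psi(\{|\zeta|\ge s\})$ contains a point $x\in\partial Q$. This set is forward invariant and avoids $Q$, so $F(x)$ is the required point. The conclusion is a closed condition on $\lambda\in\C^*$.
\end{proof}

The following parameterization is known; compare \cite{R,S1}.

\begin{thm}\label{param}
The map $\Phi:\HH_0\to\C\setminus\overline\D$ is a conformal isomorphism. For $\lambda\in\partial\HH_0$, the orbit of $c$ tends neither to $\infty$ nor to another attracting cycle.
\end{thm}

\begin{proof}
The map $\Phi$ is continuous and $\Phi^n=\psi^{-1}(v)$, so it is holomorphic. Near $\infty$,
$$\psi^{-1}(w)=\lambda w\prod_{j\ge0}\bigl(1+1/F^j(w)\bigr)^{d/n^{j+1}}.$$
For large $\lambda$ this applies to $w=v$ and gives $\Phi^n\sim g(c)\lambda^n$. Thus $\Phi$ has a single, simple pole on $\HH_0\cup\{\infty\}$. At $\partial\HH_0$ we have $|\Phi|=r\to1$. So $\Phi$ is proper of degree one. By continuity, the escape rate of $c$ vanishes on $\partial\HH_0$. Finally, attraction to another cycle is an open condition.
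\end{proof}

We have $\Phi(\bar\lambda)=\overline{\Phi(\lambda)}$ and $\Phi(\omega\lambda)=\omega\Phi(\lambda)$ for $\omega^{n-1}=1$, and $\Phi>0$ for large positive $\lambda$. Put
$$\theta_*=\frac1{2(n-1)}\le\frac1n,\qquad \FF=\{\lambda:0<\arg\lambda<2\pi\theta_*\}.$$
Then $\Phi(\HH_0\cap\FF)=\FF\setminus\overline\D$. By symmetry it suffices to study parameters in $\overline\FF$. An angle is \emph{periodic} if it is periodic under multiplication by $n$, and \emph{adic} if it has the form $j/n^k$.

We end the section with two general lemmas. The first is close to \cite[Lemma 2.6]{GYZ}.

\begin{lem}\label{lc}
If $\lambda\notin\HH_0$ and $\partial B$ is locally connected, then $\partial B$ is a Jordan curve. This applies when $F$ is geometrically finite.
\end{lem}

\begin{proof}
Let $\Omega$ be the component of $\hC\setminus\overline B$ containing $T$. If two rays land at a point $y$, they bound a Jordan domain $V_y$ disjoint from $\Omega$. For distinct $y\in\partial\Omega$ the sectors $V_y\cap B$ are disjoint. So some $y\in\partial\Omega\setminus\{v\}$ is the landing point of only one ray.

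At most $n$ of the $d$ preimages of this $y$ lie on $\partial B$. The others lie in $\overline T\setminus\overline B\subset\Omega$. Hence $F^{-1}(\Omega)$ meets $\Omega$. It avoids $\overline B$, and it is connected because $0\in\Omega$ has a single preimage. Thus $F^{-1}(\Omega)\subset\Omega$, and by Montel's theorem the Julia set lies in $\overline\Omega$. But any domain $V_y$ would contain landing points of rays, by the theorem of F.~and M.~Riesz. So no two rays land together.

For the last assertion, recall that periodic Julia components of geometrically finite maps are locally connected \cite{TY}.
\end{proof}

\begin{lem}[Pullback argument]\label{pull}
Let $(\lambda_s)_{0\le s\le1}$ be a path in $\C^*$ such that $c$ escapes for $\lambda_0$. Let $(\varphi_s)$ be an isotopy of quasiconformal maps, starting at the identity, with
$$\varphi_s(0)=0,\qquad\varphi_s(v(\lambda_0))=v(\lambda_s),\qquad \varphi_s=\psi_{\lambda_s}\circ\psi_{\lambda_0}^{-1}\ \text{ near }\infty.$$
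Let $(\tilde\varphi_s)$ be the lifted isotopy, $F_{\lambda_s}\circ\tilde\varphi_s=\varphi_s\circ F_{\lambda_0}$. If $\tilde\varphi_1$ and $\varphi_1$ are isotopic relative to the postcritical set and a neighborhood of $\infty$, then $\lambda_0^{n-1}=\lambda_1^{n-1}$.
\end{lem}

\begin{proof}
Lift the isotopy between $\varphi_1$ and $\tilde\varphi_1$ repeatedly. This gives uniformly quasiconformal maps which stabilize, and are conformal, on an exhaustion of the basin of $\infty$. Their limit is a conjugacy. It is conformal because a hyperbolic Julia set has zero area. It fixes $\infty,0,-1$, so it is the identity.
\end{proof}

\section{The cut ray in the dynamical plane}\label{cut}

Let $\Sigma=\C\setminus[0,\infty)$, and let $\mathbb H^\pm$ be the upper and lower half-planes. For $w\in\Sigma$ write $w=|w|e^{-ia(w)}$ with $0<a(w)<2\pi$. The map $g$ has $d$ univalent inverse branches $\Sigma\to\Sigma$. They have disjoint images, and they all tend to $-1$ at $0$. We select two of them by their behavior as $u\to\infty$:
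$$G_0(u)\to\infty,\quad a(G_0(u))=\frac{a(u)}n+o(1);\qquad
G_1(u)\to0,\quad a(G_1(u))=\frac{2\pi-a(u)}m+o(1).$$

\begin{lem}\label{branch}
\begin{enumerate}
\item The number $a(G_0(u))$ lies between $\pi$ and $a(u)/n$, and $a(G_1(u))$ lies between $\pi$ and $(2\pi-a(u))/m$. Moreover $G_0(\Sigma)\subset\mathbb H^-$ and $G_1(\Sigma)\subset Q$.
\item If $x>c$, or if $n=2$ and $x<-1$, then $G_0(\Sigma)$ contains all points of $\mathbb H^-$ near $x$. If $n\ge3$, its closure misses $(-\infty,-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ run along a half-line $a(u)=\text{const}\ne\pi$. Then $w=G_0(u)$ is never real, so it stays in one half-plane. The same holds for $w=G_1(u)$. With principal arguments we have, respectively,
$$na(w)=a(u)+d\arg(1+1/w),\qquad ma(w)=2\pi-a(u)-d\arg(1+w).$$
In both formulas the last term, with its sign, is positive on $\mathbb H^-$ and negative on $\mathbb H^+$. This gives the inequalities, which extend to $a(u)=\pi$ by continuity. The open set $G_0(\Sigma)$ therefore lies in $\mathbb H^-$. The set $G_1(\Sigma)$ avoids $\partial Q$, so it lies in $Q$.

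A thin connected strip in $\mathbb H^-$ along $(c,\infty)$ is mapped into $\Sigma$ and meets $G_0(\Sigma)$ near $\infty$. So it lies in $G_0(\Sigma)$. For $n=2$ the same is true along $(-\infty,-1)$. Finally, if $G_0(\Sigma)$ accumulates on $(-\infty,-1)$, the first formula gives $n\pi\le2\pi$.
\end{proof}

Let $\lambda\in\FF$ and $\alpha=(n-1)\arg\lambda\in(0,\pi)$. On the sector $S=\{w\in\Sigma:a(w)<2\pi-\alpha\}$ define two inverse branches of $F$ by
$$h_0(w)=G_0(w/\lambda^{n-1}),\qquad h_1(w)=G_1(w/\lambda^{n-1}).$$
They extend continuously with $h_0(\infty)=\infty$, $h_1(\infty)=0$ and $h_0(0)=h_1(0)=-1$. For a binary word $\omega=\omega_0\cdots\omega_{k-1}$ put $h_\omega=h_{\omega_0}\circ\dots\circ h_{\omega_{k-1}}$.

\begin{thm}[Cut ray]\label{ray}
For $\lambda\in\FF$ there is an arc $\gamma\subset S\cup\{0,\infty\}$ from $\infty$ to $0$ with the following properties.
\begin{enumerate}
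\item $\gamma=h_0(\gamma)\cup h_1(\gamma)$, and $\gamma$ moves holomorphically over $\FF$, compatibly with $F$ and $\psi$.
\item The non-escaping points of $\gamma$ form a Cantor set $\Lambda$ in the Julia set. It is the limit set of $h_0,h_1$.
\item $\psi(\zeta)\in\gamma$ if and only if $\zeta>0$. If $\lambda\notin\HH_0$, the ray of angle $0$ lands at the fixed point $\beta\in\Lambda$ of $h_0$, which is repelling for $F$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{branch}, $a(h_0(w))$ lies between $\pi$ and $(a(w)+\alpha)/n$, and $a(h_1(w))$ lies between $\pi$ and $(2\pi-\alpha-a(w))/m$. So for small $\varepsilon>0$ both branches map
$$S_\varepsilon=\{\varepsilon\le a(w)\le2\pi-\alpha-m\varepsilon\}$$
into itself. For large $M$ they also preserve the compact set $S_\varepsilon\setminus F^{-1}(\{|w|>M\})$. These compact sets exhaust $S$, and on each of them the branches contract the hyperbolic metric of $S$ uniformly. Since $h_0(S)\cap h_1(S)=\emptyset$, the limit set $\Lambda$ is a Cantor set, whose points have addresses in $\{0,1\}^{\mathbb N}$. Repelling periodic points are dense in it.

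For large $\zeta>0$ we have $a(\psi(\zeta))=\alpha/(n-1)+o(1)$, and hence $h_0(\psi(\zeta^n))=\psi(\zeta)$. Therefore
$$\rho=\bigcup_{j\ge0}h_0^j(\psi([M,\infty)))$$
is an open arc in $S$ from $\infty$ to $\beta$, with $h_0(\rho)=\rho$. Put $\gamma=\Lambda\cup\bigcup_\omega h_\omega(\overline\rho)$.

Order $\Lambda$ so that $h_0(\Lambda)<h_1(\Lambda)$, with $h_0$ increasing and $h_1$ decreasing. Its extreme points are $\beta$ and $h_1(\beta)$. The arcs $\overline\rho$ and $h_1(\overline\rho)$ join them to $\infty$ and $0$. The arc $\eta=h_{01}(\overline\rho)\cup h_{11}(\overline\rho)\subset S$ joins the endpoints of the middle gap, and its images $h_\omega(\eta)$ join the endpoints of the other gaps. All these arcs are pairwise disjoint, because $h_0,h_1$ are injective with disjoint images in $S$. They meet $\Lambda$ only at their endpoints, and their diameters tend to $0$. So $\gamma$ is an arc. Each of its points, labelled by its address and escape rate, depends holomorphically on $\lambda$.

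Finally, suppose $\psi(\zeta)\in h_\omega(\rho)$. Both this curve and the ray through $\psi(\zeta)$ are regular gradient lines of the escape rate. So they agree in the upward direction. Hence $h_\omega(\infty)=\infty$, the word $\omega$ consists of zeros, and $\zeta>0$.
\end{proof}

The graphs $\Gamma_k=F^{-k}(\gamma)$ increase with $k$. We call the components of $\hC\setminus\Gamma_k$ \emph{cells} of depth $k$. The only critical value outside $\gamma$ is $v$. So all cells are disks, and $F$ maps a cell of depth $k\ge1$ onto a cell of depth $k-1$. The degree is $2$ if the cell contains $c$, and $1$ otherwise.

An \emph{interval of depth $k$} is an interval $I=[jn^{-k},(j+1)n^{-k}]\subset[0,1]$. By Theorem \ref{ray}(3), the points $\psi(\zeta)$ with angle in the interior of $I$ lie in one cell $W(I)$ of depth $k$.

\begin{lem}\label{cells}
Distinct intervals of depth $k$ give distinct cells.
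\end{lem}

\begin{proof}
The set $\Gamma_k\setminus\{\infty\}$ is path connected. This follows by induction, since a path ending at $0$ lifts to paths ending at $-1$, and $-1$ is joined to $0$ in $\gamma$. If $W(I)=W(I')$ with $I\ne I'$, some Jordan curve in $W(I)\cup\{\infty\}$ separates the two rays whose angles are the endpoints of $I$. This is a contradiction.
\end{proof}

The arc $\gamma$ has two sides. The side $+$ is the one on which the rays of small positive angle lie near $\infty$. For a word $\omega$ of length $k$ put $e_\omega=h_\omega(\gamma)\subset\gamma$. The open set $h_\omega(S)$ meets $\Gamma_k$ exactly in the interior of the arc $e_\omega$. So there is one cell $W_\omega^\pm$ of depth $k$ along each side of $e_\omega$. Since $h_0$ preserves the direction of $\gamma$ and $h_1$ reverses it,
\begin{equation}\label{sides}
\begin{gathered}
F(W^\pm_{0\omega})=W^\pm_\omega,\qquad F(W^\pm_{1\omega})=W^\mp_\omega,\\
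W^+_{0^k}=W([0,n^{-k}]),\qquad W^-_{0^k}=W([1-n^{-k},1]).
\end{gathered}
\end{equation}

We now cut the cells by equipotentials. For $\lambda\in\FF'=\{\lambda\in\FF:r(\lambda)^n<2\}$ put
$$\GG_0=\gamma\cup\psi(\{|\zeta|\ge2\}),\qquad\GG_k=F^{-k}(\GG_0),\qquad P_0=\hC\setminus\GG_0.$$
The components of $\hC\setminus\GG_k$ are disks, called \emph{pieces} of depth $k$. If $I$ has depth $k$ and $r^{n^k}<2$, we let $P(I)\subset W(I)$ be the piece containing the points $\psi(\zeta)$ with $|\zeta|^{n^k}<2$ and angle in the interior of $I$. The set $\GG_0$ moves holomorphically over $\FF'$. This motion lifts locally to $\GG_k$ wherever $c_k\in P_0$.

\begin{lem}[Counting lemma]\label{count}
Let $j\ge1$, and let $\UU\subset\FF'$ be a domain on which $c_j\in P_0$. Let $N$ be the degree of $F^j$ on the piece of depth $j$ containing $c$. If $2^{1/n}<|\zeta|<2$, then the equation $c_j(\lambda)=\psi_\lambda(\zeta)$ has at most $N$ solutions in $\UU$.
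\end{lem}

\begin{proof}
The sets $\GG_j$ and $\GG_{j-1}\cup\{v\}$ move holomorphically along any path in $\UU$. The piece $P$ of depth $j-1$ containing $v$ contains at most $N$ preimages of $\psi(\zeta)$ under $F^{j-1}$. They belong to $\GG_j$, and at a solution $v$ is one of them. If there are more than $N$ solutions, then two of them, $\lambda_0\ne\lambda_1$, are joined by a path along which the motion of $\GG_j$ carries $v(\lambda_0)$ to $v(\lambda_1)$.

Extend the motion of $\GG_{j-1}\cup\{v\}$ along this path to an isotopy $\varphi_s$ of quasiconformal maps. Its lift $\tilde\varphi_s$ extends the motion of $\GG_j$. The isotopy $\varphi_s^{-1}\circ\tilde\varphi_s$ fixes $\GG_{j-1}$ and moves $v(\lambda_0)$ along a closed loop in the disk $P$. This loop is contractible. So $\varphi_1$ and $\tilde\varphi_1$ are isotopic relative to $\GG_{j-1}\cup\{v\}$, which contains the postcritical set. Lemma \ref{pull} gives $\lambda_0=\lambda_1$, a contradiction.
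\end{proof}

The cut ray may degenerate on $\partial\FF$, where $F$ is real. The next lemma replaces it there.

\begin{lem}[Real parameters]\label{real}
Let $\lambda\in\partial\HH_0\cap\partial\FF$. Put $E=(c,\infty)$ if $v>0$, and $E=\bigcup_{j\ge1}[1,\infty)c_j$ if $v<0$.
\begin{enumerate}
\item $v\in E$ and $F(E)\subset E\subset\R\setminus[-1,c]$.
\item There are only countably many such $\lambda$, and $F_\lambda$ is geometrically finite. If $v<0$ and $n$ is even, then $v$ is a repelling fixed point and the ray of angle $n\theta_*$ lands at $v$.
\item If $\overline\FF\ni\lambda_l\to\lambda$ and $\psi_{\lambda_l}(\zeta_l)\to x\in E$, then $\arg\zeta_l\to\arg(\lambda x)$ modulo $2\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For real $x\notin(-1,c)$ with $x\ne-1$, the map $F$ sends $[1,\infty)x$ homeomorphically onto $[1,\infty)F(x)$. If $v>0$, then $v\ge c$ by Lemma \ref{slit}. If $v<0$, the same lemma gives a point of $[v,0]$ whose orbit avoids $(-1,c)$. Then the orbit of $(-\infty,v]$ also avoids $(-1,c)$. By Theorem \ref{param}, no $c_j$ with $j\ge1$ equals $c$ or $-1$.

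(2) The sequence $c_{2j+1}$ is monotone and bounded. Its limit is a non-attracting fixed point of $F^2$. Either its multiplier is $1$, or the critical orbit is finite. These are countably many nontrivial algebraic conditions on $\lambda$. If $v<0$ and $n$ is even, then $E\subset(-\infty,-1)$. On this interval $F$ is increasing, and any fixed point has multiplier $L>1$. So $v$ is the unique fixed point there, and $(-\infty,v)$ is the ray of angle $\arg(\lambda v)/2\pi=n\theta_*$.

(3) After a small perturbation we may assume $\lambda_l\in\FF$. In this proof, graphs and cells are those of $\lambda_l$. We claim:
$$\text{if } y_l\in\Gamma_1\text{ and }y_l\to y\in E,\text{ then }y_l\in e_0\text{ for large }l.$$
Indeed, $F(y_l)$ and $F^2(y_l)$ lie in $\gamma\setminus\overline Q$, hence in $G_0(\Sigma)\subset\mathbb H^-$. We apply Lemma \ref{branch}(2) in three cases.
\begin{itemize}
\item If $v>0$, then $g(y_l)=F(y_l)/\lambda_l^{n-1}\in\mathbb H^-$ and $g'(y)>0$. So $y_l\in\mathbb H^-$, and $y_l\in G_0(\Sigma)$.
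\item If $v<0$ and $n=2$, then $y<-1$, $g(y_l)\in\mathbb H^+$ and $g'(y)<0$. Again $y_l\in G_0(\Sigma)$.
\item If $v<0$ and $n\ge3$, then one of $F(y),F^2(y)$ lies in $(-\infty,-1)$. So no such sequence exists.
\end{itemize}
This proves the claim. By induction it also holds with $\Gamma_k$ and $e_{0^k}$ in place of $\Gamma_1$ and $e_0$.

Fix $k$ and a large $M$. For large $l$, the segment from $\psi_{\lambda_l}(\zeta_l)$ to $Mx$ can meet $\Gamma_k$ only in the interior of $e_{0^k}$. So its endpoints lie in one cell, or both lie in $W^+_{0^k}\cup e_{0^k}\cup W^-_{0^k}$. By Lemma \ref{cells} their angles differ by at most $2n^{-k}$. The angle of $Mx$ tends to $\arg(\lambda x)/2\pi$, and $k$ is arbitrary.
\end{proof}

\section{$\partial\HH_0$ is a Jordan curve}\label{jordan}

The \emph{impression} $\XX_\theta$ is the set of limits of $\Phi^{-1}(\zeta)$ as $\zeta\to e^{2\pi i\theta}$. It is compact and connected. We shall show that it is a point for every $\theta\in[0,\theta_*]$.

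Until the end of Proposition \ref{mainprop}, we fix $\theta\in(0,\theta_*]$ and $\lambda\in\XX_\theta\cap\FF$. Choose $\lambda_l\to\lambda$ in $\HH_0\cap\FF$ such that $\Phi(\lambda_l)=r_le^{2\pi i\theta_l}$, where $r_l\to1$, $\theta_l\to\theta$, and $\theta_l$ is irrational. Passing to a subsequence, we assume that the closed pieces $\overline{P_{\lambda_l}(I)}$ converge in the Hausdorff metric for every $I$.

We identify a base $n$ expansion $\mathbf t$ of $t\in[0,1]$ with its nested intervals $I_k$, and put
$$Y(\mathbf t)=\bigcap_k\lim_l\overline{P_{\lambda_l}(I_k)}.$$
This is a compact connected set of non-escaping points of $F_\lambda$. It contains the accumulation set of the ray of angle $t$. For $t\in\R/\Z$, let $Y(t)$ be the union of these sets over the one or two expansions of $t$. Then $Y(t)$ is connected and upper semicontinuous in $t$, and $F(Y(t))\subset Y(nt)$. If $\zeta_l\to e^{2\pi it}$, all limit points of $\psi_{\lambda_l}(\zeta_l)$ and of $\psi_\lambda(\zeta_l)$ lie in $Y(t)$. In particular $c\in Y(\theta)$.

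\begin{lem}\label{fiber}
\begin{enumerate}
\item If $t$ is not adic, then $Y(t)$ meets no $\Gamma_k$. If $\theta<1/n$ and $t\ne0$, then $Y(t)\cap\gamma=\emptyset$.
\item If $t$ is adic, then $Y(t)$ is a single point, which is an iterated preimage of $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\omega\in\{0,1\}^{\mathbb N}$, and let $\omega|k$ be its prefix of length $k$. For a sign $\epsilon$, call $(\omega,\epsilon,\mathbf t)$ a \emph{contact} if, for each $k$, the equality $W(I_k)=W^\epsilon_{\omega|k}$ holds for infinitely many $\lambda_l$.

Suppose $x\in Y(\mathbf t)\cap\gamma$. Then $x\in\Lambda$; let $\omega$ be its address. For large $l$, a small disk about $x$ lies in $h_{\omega|k}(S)$ and meets both $e_{\omega|k}$ and $W(I_k)$. So $W(I_k)$ is one of $W^\pm_{\omega|k}$. Since cells are nested, $(\omega,\epsilon,\mathbf t)$ is a contact for some $\epsilon$.

Contacts obey three rules, where $t\in[0,1]$ is the value of $\mathbf t$.
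\begin{enumerate}
\item[(a)] Shifting $\omega$ and $\mathbf t$ gives a contact. The sign changes exactly when $\omega_0=1$.
\item[(b)] If $\epsilon=+$, then $t\le\theta$. If $\epsilon=-$, then $t\ge\theta$.
\item[(c)] If $\omega_0=1$, then the first digit of $\mathbf t$ is $0$.
\end{enumerate}
Rule (a) is \eqref{sides}. For the others, work with $\lambda_l$. By Lemma \ref{lift}, the ray from $v$ to $\infty$ lifts to an arc $\sigma$ from $\infty$ through $c$ to $0$. It leaves $\infty$ at angle $\theta_l$, and its interior meets no $\Gamma_k$. If $\theta_l\notin I$, then by Lemma \ref{cells} the cell $W(I)$ is disjoint from the Jordan curve $\gamma\cup\sigma$. It lies on the side $+$ of this curve if $I\subset[0,\theta_l)$, and on the side $-$ otherwise. This gives (b).

The graph $\Gamma_1$ consists of $n$ arcs from $-1$ to $\infty$ and $m$ arcs from $-1$ to $0$. The first $n$ arcs divide the sphere into $n$ disks, each containing one cell $W(I)$ of depth $1$. The disk containing $0$ contains $W_1^\pm$ and the interior of $\sigma$. Since $0<\theta_l<1/n$, this gives (c).

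Suppose a negative contact has $\omega_0=1$. By (a) and (c), its shift is a positive contact of value $nt$. Then (b) gives $n\theta\le nt\le\theta$, which is absurd. So every negative contact has $\omega=0^\infty$, and $t=1$ by \eqref{sides}. A positive contact therefore has either $\omega=0^\infty$ and $t=0$, or $\omega=0^j10^\infty$. In the last case its $j$-th shift has value $1/n$, and (b) gives $\theta\ge1/n$. Thus $t$ is always adic, and $x$ is an iterated preimage of $\beta$. This proves (1).

(2) It is enough to show $Y(0)=\{\beta\}$. Fix a sign $\epsilon$. Let $Y=Y(\mathbf t)$, where $\mathbf t$ is the expansion of $0$ or $1$ with $W(I_k)=W_k:=W^\epsilon_{0^k}$. Choose $k\ge2$ with $n^{-k}<\theta$. Then $c\notin W_k$ for all $\lambda_l$ with $l$ large. The same holds for $\lambda$, because a compact subset of a cell $W(I)$ of $\lambda$ lies in the cell $W(I)$ of all nearby parameters. So for all these parameters $F:W_k\to W_{k-1}$ has a holomorphic inverse $h$.

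In a fixed small disk $\Delta$ about $\beta$ we have $h=h_0$ on $W_{k-1}$. To see this, join a point of $W_{k-1}\cap\Delta$ to the nearest point of $\gamma$ and apply \eqref{sides}. Passing to the limit in $l$, we get $Y\cap F^{-1}(\beta)=\{\beta\}$. By the proof of (1), $Y\setminus\{\beta\}$ therefore avoids $\Gamma_k$.

Each component of $Y\setminus\{\beta\}$ accumulates at $\beta$, so it lies in one of the cells $W^\pm_{0^k}$ of $\lambda$. The sign must be $\epsilon$, by the persistence of compact subsets and Lemma \ref{cells}. The iterates $h^j$ tend to $\beta$ near $\beta$, hence locally uniformly on $W_k$ by Montel's theorem. If $x\in Y\setminus\{\beta\}$, its orbit returns infinitely often to the compact set $Y\setminus\Delta\subset W_k$. Along these times $x=h^j(F^j(x))\to\beta$, a contradiction.
\end{proof}

If $\theta$ is adic, the lemma shows that $F_\lambda$ is postcritically finite and that the ray of angle $\theta$ lands at $c$. If $\theta$ is not adic, the critical orbit stays in $P_0$. Then each $\GG_k$ moves holomorphically near $\lambda$, and $Y(\mathbf t)=\bigcap_k\overline{P(I_k)}$ in terms of the pieces of $\lambda$ itself. For non-adic $t$ we even have $Y(t)\subset P(I_k)$.

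\begin{pro}\label{periodic}
If $\theta$ is periodic, then the ray of angle $\theta$ of $F_\lambda$ lands at a parabolic point.
\end{pro}

\begin{proof}
Let $p$ be the period. The ray lands at a fixed point $x$ of $F^p$, which is repelling or parabolic. Suppose that it is repelling.

Put $\zeta(u)=e^{2\pi i\theta+u}$. Let $Z(u)=\{\psi_\lambda(\zeta(u))\}$ for $\operatorname{Re}u>0$, and $Z(2\pi is)=Y(\theta+s)$ for real $s$. This set-valued map is upper semicontinuous with connected values, so it preserves compactness and connectedness. Fix a small $\delta>0$ and put
$$A_j=\{u:\operatorname{Re}u\ge0,\ \delta n^{-p(j+1)}\le|u|\le\delta n^{-pj}\}.$$

The postcritical set lies in $\{0,\infty\}\cup\bigcup_{j<p}Y(n^j\theta)$. For $u\in A_0$, the set $Z(u)$ lies in a disk which avoids the postcritical set and meets $B$. For a non-adic angle, take a deep piece. For an adic angle, use Lemma \ref{fiber}. On compact subsets of such a disk, the images under inverse branches of $F^k$ have diameters tending to $0$ uniformly (the Shrinking Lemma, \cite{LM}). Cover $A_0$ by finitely many small compact connected sets. We see that the connected set $Z(A_j)$ is covered by a fixed number of sets whose diameters tend to $0$. It meets the ray, so $Z(A_j)\to\{x\}$.

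Choose a disk $\Delta\ni x$ with $c\notin\overline\Delta$ and $F^p(\partial\Delta)\cap\overline\Delta=\emptyset$, and then $j$ with $Z(A_j)\subset\Delta$. Write $\Phi(\lambda_l)=\zeta(u_l)$ with $u_l\to0$. For large $l$, the curve
$$y(s)=\psi_{\lambda_l}(\zeta(su_l)),\qquad 1\le s\le\delta n^{-pj}/|u_l|,$$
starts at $c\notin\Delta$ and lies in $\Delta$ when $su_l\in A_j$. For the largest $s$ with $y(s)\notin\Delta$, we have $y(s)\in\partial\Delta$ and $F_{\lambda_l}^p(y(s))=y(n^ps)\in\Delta$. This contradicts the choice of $\Delta$.
\end{proof}

The remaining angles need the following form of Yoccoz's lemma. It is proved in the appendix.

\begin{lem}\label{diverge}
Suppose that $\theta$ is neither adic nor periodic. Let $t$ be a non-adic angle with intervals $I_j$, and let $N_j$ be the degree of $F^j:P(I_j)\to P_0$. Then there are a piece $P^*\Subset P_0$ of some depth $q$ and a set $\mathcal J$ of positive integers, any two at least $q$ apart, such that
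$$F^j(P(I_{j+q}))=P^*\ \text{ for }j\in\mathcal J,\qquad\sum_{j\in\mathcal J}\frac1{N_j}=\infty.$$
\end{lem}

\begin{pro}[Main proposition]\label{mainprop}
Suppose that $\theta$ is neither adic nor periodic. Then $\XX_\theta=\{\lambda\}$. Moreover, $\partial B_\lambda$ is locally connected and contains $c$.
\end{pro}

\begin{proof}
Let $t$ be non-adic, and take a Jordan domain $V$ with $P^*\Subset V\Subset P_0$. Pulling $V$ back by $F^j$, $j\in\mathcal J$, we obtain disjoint annuli around $Y(t)$ with moduli at least $\operatorname{mod}(P_0\setminus\overline V)/N_j$. So $Y(t)$ is a point. Together with Lemma \ref{fiber}(2), this shows that $\psi_\lambda$ extends continuously to the unit circle, with $\psi_\lambda(e^{2\pi i\theta})=c$.

Now apply Lemma \ref{diverge} to $t=\theta$, and suppose $\XX_\theta\ne\{\lambda\}$. Below, $C$ denotes constants independent of $j$.

\emph{Step 1: test functions.} Take a smooth Jordan curve in $P_0$ which surrounds $\overline{P^*}$ and passes through $\psi(\{2^{1/n}<|\zeta|<2\})$. A thin closed neighborhood $A$ of it has smooth, positively oriented coordinates $(s,\vartheta)\in[0,1]\times\R/\Z$, with $s$ increasing toward $P^*$, such that
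$$O:=\{0\le\vartheta\le1/2\}\subset\psi(\{2^{1/n}<|\zeta|<2\}).$$
Choose a disk $D\Subset\FF'$ about $\lambda$ so small that, over $\overline D$, this inclusion persists, $\GG_q$ moves holomorphically, and $A$ separates $\overline{P^*}$ from $\GG_0$. Let $u$ be a smooth function on $\hC$ which equals $1$ on the side of $A$ containing $P^*$, equals $0$ on the other side, and is a nondecreasing function of $s$ on $A$.

Take a smaller disk $D'\Subset D$ about $\lambda$, a nondegenerate continuum $X\subset\XX_\theta\cap D'$ containing $\lambda$, and a closed disk $\Delta\subset D'\cap\HH_0$. Lemma \ref{fiber} applies to every parameter in $X$, so the critical orbit stays in $P_0$ on $X$. Let $\UU_j$ be the component of $\{\lambda'\in D:c_j\in P_0\}$ containing $X$. These sets decrease with $j$. For $j\in\mathcal J$ define
$$u_j=u\circ c_j\ \text{ on }\UU_j,\qquad u_j=0\ \text{ on }D\setminus\UU_j.$$
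This function is smooth, because $c_j\in\GG_0$ on $\partial\UU_j\cap D$. On $\UU_{j+q}$ the point $c_j$ avoids $\GG_q$, so it stays in $P^*$. Thus $u_j=1$ on $\UU_{j+q}\supset X$, and at each point at most one of the gradients $\nabla u_j$ is nonzero. Discarding finitely many $j$, we also have $u_j=0$ on $\Delta$.

\emph{Step 2: the area over $O$.} On $\UU_j\cap c_j^{-1}(O)$ write $c_j(\lambda')=\psi_{\lambda'}(\zeta_j(\lambda'))$. The function $\zeta_j$ is holomorphic and bounded by $2$. By Lemma \ref{count} it takes each value at most $N_j$ times. Since $|c_j'|\le C(1+|\zeta_j'|)$, the area formula gives
\begin{equation}\label{area}
\int_{\UU_j\cap c_j^{-1}(O)}|c_j'|^2\le CN_j.
\end{equation}

\emph{Step 3: the energy.} Choose a smooth function $\kappa$ on $\R/\Z$ with $\kappa'=1$ outside $[0,1/2]$. The form $\varpi=-\kappa(\vartheta)\,du$ is smooth on $\hC$, and $d\varpi=\kappa'(\vartheta)\,du\wedge d\vartheta$. Hence
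$$|\varpi|\le C|\nabla u|,\qquad |\nabla u|^2\,dx\wedge dy\le C\,d\varpi+C'\,\mathbf 1_O\,dx\wedge dy.$$
Let $\eta$ be a smooth cutoff function supported in $D$ and equal to $1$ on $D'$, and put $E_j=\int\eta^2|\nabla u_j|^2$. The form $\eta^2c_j^*\varpi$ has compact support in $\UU_j$. Pull the last inequality back by the holomorphic map $c_j$, and use \eqref{area}, Stokes' theorem and the Cauchy--Schwarz inequality. We get
$$E_j\le C\Bigl|\int_{\UU_j}2\eta\,d\eta\wedge c_j^*\varpi\Bigr|+CN_j\le C\sqrt{E_j}+CN_j.$$
Therefore $\int_{D'}|\nabla u_j|^2\le CN_j$.

For a finite set $\mathcal J'\subset\mathcal J$ put $M=\sum_{\mathcal J'}1/N_j$. The function $M^{-1}\sum_{\mathcal J'}u_j/N_j$ equals $1$ on $X$ and $0$ on $\Delta$. Its Dirichlet integral over $D'$ is at most $C/M$, which is arbitrarily small. This is impossible, because two disjoint nondegenerate continua in a disk form a condenser of positive capacity.
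\end{proof}

For the angle $0$ we use Lavaurs' theorem in the following form.

\begin{thm}[see \cite{Do,Sh}]\label{lavaurs}
Let $R$ be a rational map with $R(x)=x$, $R'(x)=1$ and $R''(x)\ne0$, and let $z$ be in the parabolic basin of $x$. There is a repelling Fatou parameterization $\Psi:\C\to\hC$, with $\Psi(\sigma+1)=R(\Psi(\sigma))$, which has the following property. Suppose that $R_l\to R$, that $R_l$ has a fixed point $x_l\to x$ of multiplier $e^{2\pi i\alpha_l}$, and that $N_l-1/\alpha_l\to\sigma\in\C$ for integers $N_l\to+\infty$. Then $R_l^{N_l}(z)\to\Psi(\sigma)$. Moreover, $\Psi$ is a covering over the complement of the postcritical set.
\end{thm}

\begin{pro}\label{zero}
The impression $\XX_0$ is a single point, which is a cusp.
\end{pro}

\begin{proof}
A point $x\in\C$ is fixed when $\lambda^{n-1}=x/g(x)$, and its multiplier is then $L(x)$. On $(0,\infty)$ the function $x/g(x)$ has a nondegenerate maximum at $x_+=(m+1)/(n-1)$, where $L=1$. Let $\lambda_+>0$ be the corresponding parameter. For $\lambda_+$, the orbit of $c$ increases to the parabolic point $x_+$, and $(x_+,\infty)\subset B$. For $\lambda>\lambda_+$ the whole positive axis escapes. So $\lambda_+$ is a cusp, and $(\lambda_+,\infty)$ is the parameter ray of angle $0$.

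Solving $L(x)=e^{2\pi i\alpha}$ gives a holomorphic function $\lambda(\alpha)=\lambda_++b\alpha^2+O(\alpha^3)$ with $b>0$. Put $\lambda_N(\sigma)=\lambda(1/(N-\sigma))$. By Theorem \ref{lavaurs},
\begin{equation}\label{lav}
c_N(\lambda_N(\sigma))\to\Psi(\sigma)\quad\text{locally uniformly in }\sigma\in\C.
\end{equation}
Consider the connected sets
$$\mathcal L=\{s+2\pi it:\ s>0,\ t\ge0,\ n^{-3}\le\max(s,t)\le n^{-2}\},\qquad \mathcal E_N=\Phi^{-1}(\exp(n^{-N}\mathcal L)).$$
By symmetry it suffices to prove $\mathcal E_N\to\{\lambda_+\}$, and for this we may pass to subsequences.

Let $\mathcal C$ be the set of limit points of $\psi_\lambda(e^u)$, where $u=s+2\pi it\in\mathcal L$ and $\lambda\to\lambda_+$ in $\overline\FF$. The limit points arising from $t\le n^{-3}$ form a compact subset of $\overline{\mathbb H^+}\setminus[0,x_+]$. Those arising from $t\ge n^{-3}$ form a compact subset of $\Sigma$. Indeed, they have bounded escape rate. If one of them were positive, its image would lie in $(c,\infty)$, and Lemma \ref{real}(3) would force $nt\to0$ modulo $1$. Thus $\mathcal C$ misses $[0,x_+]$ and does not separate it from $\infty$. So there is a Jordan domain $V\supset\mathcal C$ with $\overline V\subset\C\setminus[0,x_+]$.

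The set $\mathcal E_N$ contains the real parameter $\mu_N=\Phi^{-1}(\exp(n^{-N-2}))$, and $\mu_N\to\lambda_+$. Write $\mu_N=\lambda(\alpha_N)$ with $1/\alpha_N=\sqrt{b/(\mu_N-\lambda_+)}+O(1)$. Along a subsequence there are integers $M_N$ with $M_N-1/\alpha_N\to\sigma$. The critical orbit of $\mu_N$ is increasing. So the values $\Psi(\sigma+j)$, $j\in\Z$, form a nondecreasing sequence in $[x_+,\infty]$. As $j\to-\infty$ they tend to $x_+$ in a repelling petal. Hence $\Psi(\sigma)\in(x_+,\infty)\subset B_{\lambda_+}$. The escape rate $n^{M_N-N-2}$ of $c_{M_N}(\mu_N)$ therefore has a finite positive limit, and $M_N-N$ is bounded. So we may assume $\mu_N=\lambda_N(\sigma_N)$ with $\sigma_N\to\sigma_0$ and $\Psi(\sigma_0)\in\mathcal C$.

The component $U$ of $\Psi^{-1}(V)$ containing $\sigma_0$ is a bounded Jordan domain, and $\Psi(\partial U)=\partial V$. By \eqref{lav}, $c_N$ is close to $\partial V$ on $\lambda_N(\partial U)$. At the points of $\mathcal E_N$ near $\lambda_+$, it is close to $\mathcal C$. So for large $N$ the connected set $\mathcal E_N$ meets $\lambda_N(U)$ but not its boundary. Hence $\mathcal E_N\subset\lambda_N(U)\to\{\lambda_+\}$.
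\end{proof}

\begin{thm}\label{H0}
$\partial\HH_0$ is a Jordan curve.
\end{thm}

\begin{proof}
Let $0<\theta\le\theta_*$. If $\XX_\theta$ is not a point, then $\XX_\theta\cap\FF$ is uncountable, by Lemma \ref{real}(2) and symmetry. Only countably many parameters are postcritically finite or parabolic. So Lemma \ref{fiber} and Proposition \ref{periodic} exclude adic and periodic $\theta$. Proposition \ref{mainprop} excludes the other angles. With Proposition \ref{zero}, all impressions are points, and $\Phi^{-1}$ has continuous boundary values $\nu(\theta)$.

The points $\nu(0)$ and $\nu(\theta_*)$ lie on the two half-lines bounding $\FF$. Suppose that $\theta\in[0,\theta_*]$ and $\lambda=\nu(\theta)\in\partial\FF$. Lemma \ref{real}(3), with $x=v$, gives $n\theta\equiv n\arg\lambda/2\pi$ modulo $1$. Since $\theta_*\le1/n$, this forces $\theta\in\{0,\theta_*\}$. So $\nu((0,\theta_*))\subset\FF$.

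It remains to show that $\nu$ is injective on $(0,\theta_*)$. Let $\nu(\theta)=\nu(\theta')$. By Lemma \ref{fiber}, either both angles are adic or neither is. In the first case the rays of angles $\theta,\theta'$ land at $c$, and $\theta=\theta'$ by Lemma \ref{lc}. In the second case their cells of every depth contain $c$, and $\theta=\theta'$ by Lemma \ref{cells}.
\end{proof}

Thus $\VV=\C\setminus\overline{\HH_0}$ is a Jordan domain containing $0$.

\begin{pro}\label{motion}
There is a holomorphic motion $H_\lambda$ of $\hC$ over $\VV$, with base point $0$, such that $H_\lambda(\zeta)=\lambda\psi_\lambda(\zeta)$ for $|\zeta|>1$ and $\lambda\ne0$. For $\lambda\in\VV\setminus\{0\}$ we have $\overline B\cap\overline T=\emptyset$.
\end{pro}

\begin{proof}
The maps $\lambda\psi_\lambda$ are univalent, omit $0$, and are tangent to the identity at $\infty$. So they are locally bounded, and the singularity at $\lambda=0$ is removable. In the coordinate $Z=\lambda w$, the map $F$ becomes $Z\mapsto Z^n(1+\lambda/Z)^d$. Hence the limit at $\lambda=0$ is the identity. S\l odkowski's theorem now gives $H$.

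The set $B\cup T$, and hence its closure, moves holomorphically near each point of $\VV\setminus\{0\}$. So it is enough to check disjointness for small $\lambda$. Then $[0,v]\subset Q$, and Lemma \ref{slit} shows that $B$ avoids $\overline Q$. It follows that $T$ avoids $\partial Q$, so $T\subset Q$. But $\lambda\overline Q$ is close to $0$, while $\lambda\overline B$ is close to $\{|Z|\ge1\}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{basin} and \ref{cusp}]
Let $\lambda\in\VV\setminus\{0\}$. By Proposition \ref{motion}, $\partial B$ is a quasicircle. It does not contain $c$, since otherwise $c\in\partial T$ by Lemma \ref{lift}. The multiplier of a cycle of period $p$ on $\partial B$ is holomorphic on $\VV$, has modulus at least $1$, and equals $n^p$ at $0$. So the cycle is repelling.

Now let $\lambda=\nu(\theta)$ with $\theta\in[0,\theta_*]$. Either $F$ is geometrically finite or Proposition \ref{mainprop} applies. So $\partial B$ is a Jordan curve by Lemma \ref{lc}.

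If $\theta$ is not periodic, then $c\in\partial B$, and so there is no parabolic cycle. For $\theta<\theta_*$ this follows from Lemma \ref{fiber} and Proposition \ref{mainprop}. The angle $\theta_*$ is non-periodic exactly when $n$ is even, and then we use Lemmas \ref{real}(2) and \ref{lift}. If $\theta$ is periodic, the dynamical ray of angle $\theta$ lands at a parabolic point. Indeed, the last paragraph of the proof of Proposition \ref{periodic} applies to $\lambda_l$ on the parameter ray. There $u_l$ is real, so only the landing of the dynamical ray is needed.
\end{proof}

\section{Bounded escape domains are quasidisks}\label{holes}

Let $\HH\subset\VV$ be a bounded escape domain. There is an integer $k\ge1$ such that $c_k\in T$ throughout $\HH\setminus\{0\}$. Consider the phase--parameter map
$$\chi:\VV\to\hC,\qquad\chi(\lambda)=H_\lambda^{-1}(\lambda c_{k+1}(\lambda)).$$
For any holomorphic motion $H$ of $\hC$ and any meromorphic function $a$, the map $\lambda\mapsto H_\lambda^{-1}(a(\lambda))$ is constant or locally quasiregular \cite[Ch.~IV]{DH}. On $\HH$ we have $\chi=\psi^{-1}(c_{k+1})$, which is holomorphic, and $\HH$ is a component of $\{|\chi|>1\}$.

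We first look at $\lambda\to0$, where $\lambda c_2\sim g(c)^{-m}\lambda^{1-(m-1)(n-1)}$.
\begin{itemize}
\item If $1/n+1/m<1$, then $\lambda c_2\to\infty$. So $0$ lies in the McMullen domain, where $k=1$ and $\chi(0)=\infty$.
\item If $n=m=2$, then $\lambda c_j\to256^{-2^{j-2}}$ for $j\ge2$.
\item If $m=1$, then $F\to0$ and $F^2\to1/g$ locally uniformly on $\C\setminus\{0,-1\}$. The map $1/g$ preserves $(0,\infty)$, so $\lambda c_j\to0$ for all $j$.
\end{itemize}
In the last two cases $|\chi(0)|<1$. So in all cases $0\notin\partial\HH$. Since no point of $\partial\HH$ is hyperbolic, $\chi:\HH\to\hC\setminus\overline\D$ is proper.

\begin{lem}\label{inj}
The map $\chi$ is locally injective at every $\lambda\in\overline\HH\cap\VV$ with $\chi(\lambda)\ne\infty$.
\end{lem}

\begin{proof}
At $\lambda$ we have $c_k\in\overline T\setminus\{0\}$. So $0,c_1,\dots,c_k$ are distinct points outside $\overline B$, and $\overline B\cup\{0,c_1,\dots,c_k\}$ moves holomorphically near $\lambda$. Suppose that the local degree of $\chi$ exceeds $1$. Then there are $\lambda_0\ne\lambda_1$, arbitrarily close to $\lambda$, with $\chi(\lambda_0)=\chi(\lambda_1)\notin\overline\D$.

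Extend the motion along the segment $[\lambda_0,\lambda_1]$ to an isotopy $\varphi_s$ close to the identity. Its lift $\tilde\varphi_s$ is also close to the identity, and agrees with $\varphi_s$ on $\overline B\cup\{0\}$. The map $\varphi_1$ sends $c_j(\lambda_0)$ to $c_j(\lambda_1)$ for $1\le j\le k+1$. Since $F$ is locally injective at $c_1,\dots,c_k$, the map $\tilde\varphi_1$ does the same for $1\le j\le k$. Thus $\varphi_s^{-1}\circ\tilde\varphi_s$ moves these $k$ points along small closed loops. So $\varphi_1$ and $\tilde\varphi_1$ are isotopic relative to $\overline B$ and the postcritical set. This contradicts Lemma \ref{pull}.
\end{proof}

It follows that $\chi:\HH\to\hC\setminus\overline\D$ is branched only over $\infty$. Hence $\HH$ is a disk, and $1/\chi$ is a power of a Riemann map of $\HH$.

\begin{pro}\label{inside}
$\overline\HH\cap\overline{\HH_0}=\emptyset$.
\end{pro}

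\begin{proof}
Suppose $\lambda=\nu(\theta)\in\partial\HH$. By symmetry we assume $\theta\in[0,\theta_*]$.

\emph{Step 1: $\theta$ is adic, periodic, or equal to $\theta_*$.} Assume that $\theta\in(0,\theta_*)$ is not adic. Let $I\ni\theta$ and $I'\ni n^k\theta$ be intervals of the same positive depth. For all parameters near $\lambda$ we have $c\in W(I)$ and $c_k\in W(I')$. Take such a parameter in $\HH$. By Lemma \ref{cells}, the point $c_{k+1}\in B\cap F(W(I'))$ has a preimage in $B\cap W(I')$. It also has the preimage $c_k\in T\cap W(I')$. So $c\in W(I')$, and $I=I'$. As the depth is arbitrary, $n^k\theta=\theta$.

\emph{Step 2: approach along a ray.} By Step 1, $\partial\HH\cap\partial\HH_0$ is countable. On the part of a prime end impression of $\HH$ which lies in $\VV$, the map $\chi$ is constant; so this part is countable too. Hence all these impressions are points. We can therefore choose $\lambda_l\to\lambda$ in $\HH$ with $\arg\chi(\lambda_l)$ constant. By symmetry we assume $\lambda_l\in\overline\FF$.

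For $j>k$, the angle $t_j$ of $c_j(\lambda_l)$ does not depend on $l$. We claim that $t_j=n^j\theta$ for large $j$. If $\lambda\in\partial\FF$, this is Lemma \ref{real}(3), since $\arg(\lambda c_j)=n^j\arg\lambda$. If $\lambda\in\FF$ and $\theta$ is periodic, it follows from Lemma \ref{cells} as in Step 1. If $\lambda\in\FF$ and $\theta$ is adic, then $c_j(\lambda_l)\to\beta$ for large $j$, and $t_j=0$ by \eqref{sides} and Lemma \ref{cells}.

\emph{Step 3: $\theta$ is not periodic.} The ray of angle $n\theta$ of $F_\lambda$ lands at $v$. For large $j$, the map $F^{j-1}$ sends it to a fixed ray landing at the repelling point $c_j$. The closure of this fixed ray moves continuously with the parameter. So the ray segments from $c_j(\lambda_l)$ to $\infty$ converge uniformly to it. The closed ray of angle $n\theta$ contains no critical point of $F^{j-1}$ other than $\infty$. Hence, for large $l$, the lift of that segment starting at $v(\lambda_l)$ ends at $\infty$. This gives $v(\lambda_l)\in B$, a contradiction.

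\emph{Step 4: $\theta$ is periodic.} We take a rescaled limit of the rays; compare \cite{PZ}. The point $c$ lies in a periodic parabolic Fatou component $\mathcal A$, of period $p$ say. We have $n^p\theta=\theta$. For $\lambda\in\FF$ this holds because $\mathcal A$ meets no $\Gamma_j$. For $\theta=0$ it is trivial. For $\theta=\theta_*$ the angle has period $2$, and $p$ is even because the signs of the $c_j$ alternate.

Fix a large multiple $j$ of $p$, and write $c_j(\lambda_l)=\psi_{\lambda_l}(e^{2\pi i\theta+\varepsilon_l})$ with $\varepsilon_l\to0^+$. On the half-plane $\operatorname{Re}u>0$, the maps
$$u\mapsto\psi_{\lambda_l}(e^{2\pi i\theta+\varepsilon_lu})$$
omit $0,-1,\infty$ and are injective on larger and larger strips. A subsequence converges to a map $\Xi$ with
$$\Xi(1)=c_j,\qquad\Xi(n^pu)=F^p(\Xi(u)).$$
Since $c_{j+p}\ne c_j$, the map $\Xi$ is univalent. Its image is an $F^p$-invariant domain omitting three points, so it lies in $\mathcal A$. Also $F^p$ is injective on this image, which therefore does not contain $c$.

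Let $\varphi:\mathcal A\to\C$ be the attracting Fatou coordinate with $\varphi(c)=0$. As $c$ is the only critical point of $F^p$ in $\mathcal A$, the map $\varphi$ is a covering over $\C\setminus\Z$. It has an inverse branch on the right half-plane, continuous up to the boundary, which sends each integer $s\ge0$ to $c_{ps}$. By the functional equation, $\varphi\circ\Xi$ is injective. So $\varphi(\Xi((0,\infty)))$ projects to an essential simple closed curve through $0$ in $\C/\Z$. Such a curve is isotopic to $\R/\Z$ relative to $0$. Hence its arc from $s$ to $s-1$ is homotopic to the straight segment, through arcs whose interiors avoid $\Z$. For $s\ge1$, the lift of this arc starting at $c_{ps}$ therefore ends at $c_{p(s-1)}$. Descending from $s=j/p$, we find $c\in\Xi((0,\infty))$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
By Proposition \ref{inside} and Lemma \ref{inj}, near each point of $\partial\HH$ the map $\chi$ is a quasiconformal homeomorphism which sends $\HH$ to the outside of the unit circle. Since $\HH$ is a disk, $\partial\HH$ is a Jordan curve. It is locally a quasiarc, hence a quasicircle.

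Let $\lambda\in\partial\HH\cap\partial\HH'$, where $\HH'$ is also a bounded escape domain. Since $\overline B\cap\overline T=\emptyset$, the orbit of $c$ first enters $\overline B$ at time $k+1$. So $\HH$ and $\HH'$ have the same $k$ and the same $\chi$. Local injectivity at $\lambda$ gives $\HH=\HH'$.
\end{proof}

\section{Hyperbolic components of non-escape type}\label{other}

Let $\mathcal B$ be a hyperbolic component on which $F$ has an attracting cycle $w_0,\dots,w_{p-1}$ in $\C$. Its multiplier is $\mu(\lambda)=\prod_jL(w_j)$. For $m=1$ the puncture $0$ can lie on $\partial\mathcal B$, and we must exclude that $\partial\mathcal B$ passes through it twice.

\begin{lem}\label{puncture}
If $0\in\partial\mathcal B$, then $m=1$, and $\mu(\lambda)\to(-1)^p$ as $\lambda\to0$ in $\mathcal B$.
\end{lem}

\begin{proof}
Let $\lambda\to0$ along a sequence for which each $w_j$ has a limit $w_j^*\in\hC$. Indices are taken modulo $p$. Note that $L(\infty)=n$, $L(0)=-m$, $L(-1)=\infty$ and $L(c)=0$.

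Suppose $m\ge2$. Some $j$ has $|L(w_j^*)|\le1$, so $w_j^*\notin\{0,-1,\infty\}$. Then
$$\lambda w_{j+2}\sim g(w_j^*)^{-m}\lambda^{1-(m-1)(n-1)}$$
has a nonzero limit in $\hC$. In the coordinate $Z=\lambda w$, the map $F$ tends to $Z^n$ away from $0$. So $\lambda w_{j+s}$ has a nonzero limit for every $s\ge2$. This contradicts periodicity, because $\lambda w_j\to0$.

So $m=1$, and $F^2\to G=1/g$ on $\C\setminus\{0,-1\}$. The map $G(w)=w/(1+w)^d$ has a parabolic fixed point at $0$. Its critical points are $-1\mapsto\infty\mapsto0$, and $c$, whose orbit decreases to $0$. Hence all its other cycles are repelling.

No $w_j^*$ equals $c$, since $c$ is not periodic under $G$. So the factors $L(w_j)$ are bounded away from $0$. Their product is bounded, so no $w_j^*$ equals $-1$. Suppose some $w_j^*\notin\{0,\infty\}$. Then $w^*_{j+2s}=G^s(w_j^*)\ne0$ and $w^*_{j+2s+1}=0$ for all $s\ge0$. So $p$ is even and $\mu\to(G^{p/2})'(w_j^*)$, which has modulus greater than $1$. This is impossible. Thus every $w_j^*$ is $0$ or $\infty$, and $|\mu|<1$ forces all of them to be $0$.
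\end{proof}

\begin{thm}\label{nonescape}
The multiplier extends to a homeomorphism $\mu:\overline{\mathcal B}\to\overline\D$.
\end{thm}

\begin{proof}
The component $\mathcal B$ is bounded. At a point of $\partial\mathcal B\setminus\{0\}$, every limit of the attracting cycle is an indifferent cycle. By Epstein's form of the Fatou--Shishikura inequality \cite[Theorem 1]{E}, the number of indifferent cycles of a rational map is at most the number of infinite tails of critical orbits. For $F$ that number is at most one. So the limit cycle is unique. Together with Lemma \ref{puncture}, this shows that $\mu$ extends continuously to $\overline{\mathcal B}$, with $|\mu|=1$ on $\partial\mathcal B$. In particular $\mu:\mathcal B\to\D$ is proper.

The Fatou component containing $c$ is a periodic disk whose return map has degree two. The usual quasiconformal surgery, as in \cite{QRWY}, changes its multiplier continuously to any nearby value. The surgery preserves the orbit $-1\mapsto0\mapsto\infty\mapsto\infty$ and its local degrees $d,m,n$. A rational map of degree $d$ with this portrait is a multiple of $g$. So $\mu$ has a continuous local section through every point of $\mathcal B$. It is therefore unbranched, and hence a conformal isomorphism.

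The inverse of $\mu$ is a bounded branch of an algebraic function on $\D$, so it extends continuously to $\overline\D$. The two continuous extensions are inverse to each other.
\end{proof}

Theorem \ref{main} follows from Theorems \ref{H0}, \ref{quasi} and \ref{nonescape}.

\section{Appendix: the divergence lemma}

We prove Lemma \ref{diverge}. The argument is the tableau argument of Branner, Hubbard and Yoccoz, as presented in \cite{M2}. Here it is written in terms of digits, and adapted to annuli whose two boundaries differ in depth by $q$ rather than by $1$.

Let $\mathbf a=a_0a_1\cdots$ and $\mathbf t=t_0t_1\cdots$ be the expansions of $\theta$ and $t$. Let $u_k=a_0\cdots a_{k-1}$; these words are the \emph{prefixes}. A piece $P(I)$ contains $c$ exactly when the word of $I$ is a prefix. Hence $N_j=2^{b_{\mathbf t}(j)}$, where
$$b_{\mathbf t}(j)=\#\{0\le i<j:\ t_i\cdots t_{j-1}\text{ is a prefix}\}.$$

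Call a word \emph{admissible} if its piece is compactly contained in $P_0$. The shifts of a non-adic expansion accumulate on an expansion whose value is neither $0$ nor $1$. Since $\theta$ is not adic, $\theta<1/n$. So by Lemma \ref{fiber}(1), every non-adic expansion contains some admissible word infinitely often. It suffices to find an admissible word $w$, of length $q$ say, such that
\begin{equation}\label{sum}
\sum_{j:\ t_j\cdots t_{j+q-1}=w}2^{-b_{\mathbf t}(j)}=\infty.
\end{equation}
We then obtain $\mathcal J$ by restricting $j$ to a suitable residue class modulo $q$.

\medskip\noindent\textbf{The case $\mathbf t=\mathbf a$.}
Let $w$ be an admissible word occurring infinitely often in $\mathbf a$. For $x\ge1$, let $\tau(x)$ be the largest $k<x$ such that $u_x$ ends with $u_k$. Then
$$\tau(x+1)\le\tau(x)+1,\qquad b_{\mathbf a}(x)=b_{\mathbf a}(\tau(x))+1.$$
If $\tau$ is bounded, so is $b_{\mathbf a}$, and \eqref{sum} holds. Assume that $\tau$ is unbounded. Since $\mathbf a$ is not periodic, all large $k$ have the following property:
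\begin{equation}\label{sep}
\text{distinct occurrences of $u_k$ in $\mathbf a$ start at least $q$ positions apart.}
\end{equation}
Call $k$ \emph{marked} if it satisfies \eqref{sep} and $w$ occurs at position $k$. A \emph{child} of a marked $k$ is a marked $x$ with $\tau(x)=k$. A marked $k$ is \emph{excellent} if every occurrence of $u_k$ is followed by $w$. Children of an excellent integer are clearly excellent. Let $k$ be marked.

\smallskip
(i) \emph{If $\tau(y)\le k$, then $k$ has a child $x\ge y$. In particular, $k$ has a child.}

Let $z>y$ be minimal with $\tau(z)=k+q$, and put $x=z-q\ge y$. Then $x$ is marked and $k\le\tau(x)<k+q$. By \eqref{sep}, $\tau(x)=k$.

\smallskip
(ii) \emph{If $k$ is excellent, it has at least two children.}

Let $j>0$ be the first position at which $u_k$ occurs again. Then $k+j$ is a child. Let $y>k+j$ be minimal such that $u_y$ does not have period $j$. Suppose $\tau(y)>k$. Then $u_k$ occurs inside $u_{y-1}$ at the position $i=y-\tau(y)$. By the minimality of $j$, the number $i$ is a multiple of $j$. So $a_{y-1}=a_{y-1-i}=a_{y-1-j}$, contrary to the choice of $y$. Hence $\tau(y)\le k$, and (i) gives a second child.

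\smallskip
(iii) \emph{If a child $x=k+j$ of $k$ is not excellent, then $k$ has another child.}

Let $i$ be the first position at which $u_x$ occurs without being followed by $w$. Let $y$ be minimal such that $a_i\cdots a_{y-1}$ is not a prefix. Then $i+x<y\le i+x+q$. Suppose $\tau(y)>k$, and put $i'=y-\tau(y)$. Then $a_{i'}\cdots a_{y-1}$ is a prefix, $0<i'<i+j+q$, and $i'\ne i$. Each remaining possibility is contradictory.
\begin{itemize}
\item If $i'<i$, then $u_x$ occurs at $i-i'$ without being followed by $w$.
\item If $i<i'<i+j$, then $\tau(x)\ge i+x-i'>k$.
\item If $i'=i+j$, then $a_{i+x}\cdots a_{y-1}$ is an initial part of $w$, so $a_i\cdots a_{y-1}$ is a prefix.
\item If $i'>i+j$, then the occurrences of $u_k$ at $i+j$ and $i'$ violate \eqref{sep}.
\end{itemize}
So $\tau(y)\le k$, and (i) gives a child larger than $x$.

\smallskip
If there is an excellent integer, then it and all its descendants have at least two children, by (ii). If there is none, every marked integer has at least two children, by (i) and (iii). In both cases some marked $k$ has at least $2^s$ descendants of generation $s$, for every $s$. Each of them contributes $2^{-b_{\mathbf a}(k)-s}$ to \eqref{sum}. So the series diverges.

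\medskip\noindent\textbf{The general case.}
If some prefix does not occur in $\mathbf t$, then $b_{\mathbf t}$ is bounded. We take any admissible word which occurs infinitely often in $\mathbf t$.

Otherwise, take the word $w$ used for $\mathbf a$. For each position $j$ of $w$ in $\mathbf a$, let $i(j)$ be the first position of $u_{j+q}$ in $\mathbf t$. Then $w$ occurs in $\mathbf t$ at $j'=i(j)+j$, and $j'$ is strictly increasing in $j$. By the minimality of $i(j)$, no prefix of length at least $j+q$ is a final part of $t_0\cdots t_{j'-1}$. So $b_{\mathbf t}(j')\le b_{\mathbf a}(j)+q$, and \eqref{sum} for $\mathbf t$ follows from \eqref{sum} for $\mathbf a$. \qed

\end{document}
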